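\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Bd}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

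\title[Hyperbolic orbifolds and 5-manifolds]{Hyperbolic orbifold representation\\ of 5-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed connected PL $5$-manifold, orientable or not, is PL homeomorphic to the quotient of hyperbolic $5$-space by a finite index subgroup of one fixed cocompact Coxeter group. For closed manifolds of dimension five, this answers a question of Gromov and its stronger form proposed by Panov and Petrunin. It follows that every such manifold is the quotient of a closed hyperbolic manifold by a finite group of isometries, and that the orientable ones are coverings of $S^5$ branched over one fixed complex, with branching indices at most five.
\end{abstract}

\maketitle

\section{Introduction}

Alexander \cite{Al} showed that all closed orientable PL $n$-manifolds are branched coverings of $S^n$. In low dimensions this representation can be made very economical. Three sheets are enough in dimension $3$, by the theorem of Hilden, Hirsch and Montesinos, and four are enough in dimension $4$ \cite{Pi,IP}. Non-orientable counterparts are due to Berstein--Edmonds \cite{BE} in dimension $3$ and to Bais--Piergallini--Zuddas \cite{BPZ} in dimension $4$.

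In these results the degree is bounded, while the branch set depends on the manifold. One can ask instead for a fixed branch set and bounded branching indices. Hilden--Lozano--Montesinos--Whitten \cite{HLMW} achieved this in dimension $3$, in a geometric form. They found a cocompact group of isometries of $\Hy^3$ such that every closed orientable $3$-manifold is the quotient of $\Hy^3$ by one of its finite index subgroups.

Gromov \cite{Gr} asked whether every compact smooth $n$-manifold is PL homeomorphic to the underlying space of a hyperbolic orbifold. Panov--Petrunin \cite[Section 2]{PP} asked further whether all these orbifolds can be chosen to cover a single one. They realized all finitely presented groups as fundamental groups of underlying spaces in dimensions $3$ and $4$, and they gave reasons to expect a negative answer for large $n$. In dimension $4$, Stover \cite{St} realized $\CP^2$ and Lin--Martelli \cite{LM} realized infinitely many symplectic manifolds. These constructions use compact right-angled polytopes or compact Coxeter simplices, and neither exists in $\Hy^n$ for $n\geq5$ (see \cite{Vi,PV}).

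\medskip

Here we answer both questions for closed manifolds of dimension $5$. We work in the PL category, which is equivalent to the smooth one in this dimension.

Let $\phi=(1+\sqrt5)/2$, and realize $\Hy^5$ by means of the quadratic form $f=-\phi x_0^2+x_1^2+\dots+x_5^2$. Let $r_1,\dots,r_7$ be the reflections in the vectors
\begin{gather*}
\alpha_1=\phi^{-1}e_0+\phi e_1,\qquad \alpha_i=e_i-e_{i-1}\quad(2\leq i\leq5),\\
\alpha_6=-e_5,\qquad \alpha_7=\phi e_0+e_1+\dots+e_5 .
\end{gather*}
They generate a Coxeter group $\Lambda$ with diagram
\[
r_1\overset{5}{\text{------}}r_2\,\text{------}\,r_3\,\text{------}\,r_4\,\text{------}\,r_5\overset{4}{\text{------}}r_6\cdots\cdots r_7 ,
\]
whose fundamental domain is a compact simplicial prism $\Xi$ \cite{Ka}. The dots mean that the last two mirrors are disjoint. The following theorems are proved in Section \ref{sec:proofs}.

\begin{thm}\label{ThmA}
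For every closed connected PL $5$-manifold $X$, orientable or not, there is a finite index subgroup $\Gamma<\Lambda$ such that $X$ is PL homeomorphic to $\Hy^5/\Gamma$.
\end{thm}

\begin{thm}\label{ThmB}
Every closed connected PL $5$-manifold $X$ is the quotient of a closed orientable hyperbolic $5$-manifold by a finite group of isometries. If $X$ is orientable, then it is also a branched covering of $S^5$, viewed as the double of $\Xi$, with branch set in the $3$-skeleton of $\Xi$. The branching indices over a $3$-face with dihedral angle $\pi/m$ divide $m$, and in particular they are at most $5$.
\end{thm}

The proof has a geometric part and a topological part. In the first one, we construct a Coxeter polytope whose facets can be merged so as to imitate a certain truncated cube. This gives an orbifold structure to any manifold obtained by folding together pieces of suitably cubulated manifolds. In the second one, we show that every closed $5$-manifold arises in this way. Since cubulations can be subdivided, an $h$-principle reduces this claim to a statement about the tangent bundle, which follows from the Wu relations.

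Several ideas are borrowed. Merging facets occurs in \cite{HLMW} and is developed in \cite{LM}. Enlarging a Coxeter polytope across facets with even angles goes back at least to Allcock \cite{All}. Our gluing is a variant of the reflection trick of Davis \cite{Da}, the folds are those of Po\'enaru \cite{Po}, and the $h$-cobordism in Section \ref{sec:gluing} is in the spirit of Cohen \cite{Co2}.

\section{Notation and conventions}\label{sec:notation}

We write $K'$ for a derived subdivision of a complex $K$. The \textsl{nerve} of a simple polytope is the triangulation of its boundary dual to the faces. We identify its vertices with the facets.

Let $\lambda\colon T\to K$ be a simplicial map, where $T$ triangulates a closed $n$-manifold, and let $\kappa$ be a simplex of $K$. The \textsl{fiber} over $\kappa$ is the preimage of an interior point of $\kappa$. The \textsl{block} $D(\kappa,\lambda)$ is the union of the dual cells of the simplices mapped onto $\kappa$. By \cite[Section 5]{Co1}, a non-empty block is a compact manifold of dimension $n-\dim\kappa$. Its boundary is the union of the blocks of the simplices properly containing $\kappa$, and it collapses to the fiber over $\kappa$. These facts are local, and they remain valid if distinct simplices of $K$ have the same vertices.

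A PL map of compact polyhedra with contractible point inverses is a homotopy equivalence. Hence contractibility of fibers is preserved under composition. It is also preserved on passing from $\lambda$ to the derived map $T'\to K'$.

\begin{lemma}\label{lem:carrier}
Let a polyhedron be decomposed into a finite family $L$ of compact manifolds with disjoint interiors, the boundary of each being a union of members of $L$. Let $T$ be a triangulation in which every union of members is a full subcomplex. Send each vertex of $T$ to its \textsl{carrier}, the member containing it in the interior. This defines a simplicial map to the complex of chains of $L$, whose fiber over $\sigma_0<\dots<\sigma_j$ is homotopy equivalent to $\sigma_0$.
\end{lemma}

\begin{proof}
By fullness, adjacent vertices have comparable carriers. The fiber is a union of products of simplices, one for each simplex of $T$ whose vertices have exactly the given carriers. If $j>0$, dropping the vertices with carrier $\sigma_j$ projects it to the fiber over $\sigma_0<\dots<\sigma_{j-1}$. The preimage of a point coming from a simplex $\alpha\subset\sigma_{j-1}$ is the subcomplex of the ball $\lk(\alpha,\sigma_j)$ spanned by its interior vertices. The boundary of this ball is full, so that subcomplex is a deformation retract of the open ball. Thus the projection is a homotopy equivalence. For $j=0$, the fiber is a deformation retract of $\Int\sigma_0$ for the same reason.
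\end{proof}

Let $W$ be the Coxeter group with generators $s_1,\dots,s_5$, where $s_1s_2$ and $s_3s_4$ have order $4$ and all other pairs commute. We realize $W$ in $\Lambda$ as a group fixing the point $o\in\Hy^5$ represented by $e_0$. Namely, $s_1$ exchanges $x_1,x_2$ and $s_3$ exchanges $x_3,x_4$, while $s_2,s_4,s_5$ change the signs of $x_2,x_4,x_5$ respectively. The five generators are pairwise non-conjugate in $W$.

The mirrors of $W$ cut the unit sphere at $o$ into a simplicial complex $\Sigma$. Its fundamental simplex $\Delta$ has vertices $1,\dots,5$, and $s_j$ fixes the facet opposite to $j$. We identify the faces of $\Delta$ with the non-empty subsets $I\subset\{1,\dots,5\}$.

Let $Q_0$ be the cone over $\Delta$, with the following facets: the cone $m_j$ over the facet of $\Delta$ opposite to $j$, and the cell $h_I\subset\Delta$ dual to the vertex $I$ of $\Delta'$. A family of these facets has non-empty intersection exactly when the sets $I$ involved form a chain and contain none of the indices $j$ involved.

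\begin{definition}\label{def:pattern}
A \textsl{gluing pattern} is a finite set $\Omega$ with involutions $s_j$ and $t_I$ such that the $s_j$ define an action of $W$, $t_I$ commutes with $s_j$ for $j\notin I$, and $t_I$ commutes with $t_J$ for $I\subset J$. Its \textsl{realization} $|\Omega|$ is the quotient of $\Omega\times Q_0$ by $(\omega,p)\sim(s_j\omega,p)$ for $p\in m_j$ and $(\omega,p)\sim(t_I\omega,p)$ for $p\in h_I$.
\end{definition}

\section{Merging the facets of a Coxeter polytope}\label{sec:merging}

The aim of this section is a hyperbolic substitute for $Q_0$.

\begin{proposition}\label{prop:block}
There is a compact polytope $Q\subset\Hy^5$, bounded by mirrors of $\Lambda$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every dihedral angle has the form $\pi/2k$, and the facets $M_1,\dots,M_5$ through $o$ bound a chamber of $W$.
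\item The other facets can be grouped into sets $F_I$ so that a family of sets $M_j,F_I$ meets exactly when the corresponding facets $m_j,h_I$ of $Q_0$ meet. The intersection is then a contractible manifold of the same dimension as in $Q_0$, whose boundary is the union of the smaller intersections.
\end{enumerate}
\end{proposition}

Put $H=\langle r_1,\dots,r_5\rangle$. This group preserves the mirror $\Pi$ of $r_7$ and acts on it with a compact simplex as fundamental domain. The union $R=H\cdot\Xi$ is a right-angled polytope with infinitely many facets. One of them is $\Pi$. The others are compact and disjoint from $\Pi$, each being a translate of the union of the images of the sixth facet of $\Xi$ under the finite group $\langle r_1,\dots,r_4\rangle$.

We call the $\Lambda$-translates of $R$, of $\Pi$ and of the mirror of $r_6$ respectively \textsl{rooms}, \textsl{floors} and \textsl{walls}. Rooms tessellate $\Hy^5$, and the stabilizer of $R$ is $H$. Floors are disjoint from walls, and two distinct walls are either orthogonal or ultraparallel. A wall meets a room in at most one compact facet. The five \textsl{coordinate hyperplanes} $x_i=0$, $i\geq1$, are walls.

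We use the theorem of Bugaenko \cite{Bu} that $\Lambda$ contains every reflection of $\Hy^5$ preserving the lattice $\Z[\phi]^6$.

\begin{lemma}\label{lem:floor}
Let $E<H$ be generated by at most two commuting reflections. Then $\Pi$ has an $E$-invariant tessellation by compact right-angled polytopes, cut out by mirrors of $\Lambda$ orthogonal to $\Pi$.
\end{lemma}

\begin{proof}
The diagram of $H$ has only odd labels, so $E$ is conjugate to a subgroup generated by commuting standard generators. Conjugating further, by elements of $\langle r_2,r_3\rangle$ and $\langle r_4,r_5\rangle$, we may assume $E<\langle r_1,\dots,r_4\rangle$. The root system of this group of type $H_4$ is the binary icosahedral group, up to scale. Hence the roots defining $E$ are part of a system $\beta_1,\dots,\beta_4$ of mutually orthogonal roots.

The Gram determinants of $\alpha_1,\dots,\alpha_4$ and of $\alpha_1,\dots,\alpha_5$ are $\phi^{-4}$ and $-2\phi^{-3}$. As the first is a unit, the $\Z[\phi]$-span of $\alpha_1,\dots,\alpha_5$ contains a vector $z$ orthogonal to $\alpha_1,\dots,\alpha_4$ with $f(z)=-2\phi$. In the basis $z,\beta_1,\dots,\beta_4$ of $\alpha_7^\perp$, the form $f$ therefore becomes $2f_4$, where $f_4=-\phi x_0^2+x_1^2+\dots+x_4^2$.

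For the form $f_4$, the vectors $\alpha_1,\dots,\alpha_4,-e_4$ define the Coxeter simplex $[5,3,3,4]$. The translates of its last mirror, which include the four coordinate hyperplanes, cut $\Hy^4$ into right-angled $120$-cells. They are orthogonal to integral vectors with $f_4=1$. Written in the basis above, these are vectors of $\Z[\phi]^6$ orthogonal to $\alpha_7$ with $f=2$. The corresponding reflections preserve the lattice, so they belong to $\Lambda$. Those in $\beta_1,\dots,\beta_4$ are among them, so the tessellation is $E$-invariant.
\end{proof}

Let $P^\infty$ be a $W$-invariant convex union of finitely many rooms, with $o$ in its interior and all their floors in its boundary. Let $\cW$ be a finite set of walls, which we enlarge to contain those separating the rooms of $P^\infty$. We now make $P^\infty$ compact by \textsl{capping it away from $\cW$}.

The stabilizer in $W$ of one of the rooms fixes a point of its floor, and is the stabilizer of that point. It contains no reflection in a wall, so it is generated by at most two commuting reflections. By Lemma \ref{lem:floor}, the floor contains arbitrarily large invariant compact right-angled polytopes. Choose one, and keep only the part of the room that projects orthogonally to it. We do this $W$-equivariantly for all rooms, with polytopes so large that the new side facets miss all the walls in $\cW$.

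The side mirrors preserve the room, so they meet its walls at angles $\pi/2$ or $\pi/4$. The result is thus a compact convex $W$-invariant polytope $P$, bounded by mirrors of $\Lambda$, with dihedral angles $\pi/2$ and $\pi/4$. Its facets either lie in walls or are \textsl{cap facets} (floors and sides), and the latter are disjoint from $\cW$.

A family of walls crossing $P$ divides $\Bd P$ into \textsl{sign regions}. These are the closures of the sets of points with a given position, on it or on either side, relative to each wall of the family.

\begin{lemma}\label{lem:signs}
Let $\cW$ be a finite set of walls disjoint from the cap facets of $P$. Suppose that, whenever two facets $u,u'$ meet or coincide, the walls of $\cW$ meeting $u\cup u'$ have a common point in $\Int P$. Then the nerve of $P$ and the sign regions satisfy the hypotheses of Lemma \ref{lem:carrier}. The carrier of $u$ lies on the walls which meet $u$, and on the same side as $u$ of the other ones.
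\end{lemma}

\begin{proof}
Let $F$ be a face whose facets all lie in walls, with outward unit normals $n_i$. Orthogonal projection to the plane of $F$ is given by $x\mapsto x-\sum(x,n_i)n_i$. Since distinct outward normals of $P$ have non-positive products, it sends $\Int P$ into $\Int F$. It also preserves every hyperplane orthogonal to the facets containing $F$. Hence a wall crossing $\Int P$ meets $F$ if and only if it meets the hyperplanes of all these facets. Moreover, $\Int F$ contains a point lying on all the walls of $\cW$ that meet $F$.

Use such points as barycenters. Then the walls of $\cW$ intersect $\Bd P$ in subcomplexes of the nerve, and the open simplex dual to a face has the same position as that face. The sign regions are manifolds, as the walls are orthogonal to each other and to the facets they meet.

It remains to check fullness. For this it suffices to show that, for adjacent facets $u,u'$, one of the two sets of walls meeting them contains the other. Indeed, the carrier of any simplex is then the carrier of one of its vertices. Suppose that $A$ meets $u$ but not $u'$, and $B$ meets $u'$ but not $u$. Then $A$ and the hyperplane of $u'$ are ultraparallel. Both $B$ and the hyperplane of $u$ are orthogonal to each of them, so both contain their common perpendicular. Thus $B$ meets the hyperplane of $u$, and hence $u$ itself, a contradiction.
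\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
We construct a polytope $P$ and an equivariant simplicial map from its nerve to $\Sigma'$ with contractible blocks. Then we pass to a chamber of $W$.

\smallskip\noindent\textbf{Step 1: the coordinate hyperplanes.}
Let $O$ be the union of the $32$ rooms containing $o$. It is a convex right-angled polytope, and its facets in walls are compact. Let $\cA_1$ be the finite set of facets of $O$ meeting a coordinate hyperplane. Let $\cA$ consist of these facets and of all their neighbors. We use the same symbols for the walls containing them.

Cap $O$ away from $\cA$ and the coordinate hyperplanes, and let $K_0$ be the nerve of the result. The sign regions of the coordinate hyperplanes are balls, arranged as the simplices of the boundary of the cross-polytope. Let $K$ be the barycentric subdivision of this boundary. Lemmas \ref{lem:carrier} and \ref{lem:signs} give an equivariant simplicial map
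\[\lambda\colon K_0\to K\]
with contractible fibers. A facet outside $\cA_1$ is sent to the vertex representing the open orthant which contains it. Consequently, every simplex whose image has positive dimension has a vertex in $\cA_1$, and so has all its vertices in $\cA$.

\smallskip\noindent\textbf{Step 2: one more subdivision.}
For $A\in\cA$, let $A^+$ be the closed half-space bounded by $A$ and not containing $o$. If $A,B\in\cA$ are not adjacent, then $A^+$ and $B^+$ have disjoint closures at infinity.

Consider the union of all rooms that meet a large ball about $o$ and are not separated from $o$ by a floor. Its convex hull in the tessellation by rooms is again a finite union of rooms. Cap it away from $\cA$ and call the result $P$, with nerve $T$. If the ball is large enough, the facets $\cA$ of $O$ lie in $\Int P$, and the walls bounding $P$ have arbitrarily small visual diameter from $o$. For a facet $u$ of $P$, put
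\[S(u)=\{A\in\cA \mid u\cap A^+\neq\emptyset\}.\]
For adjacent facets $u,u'$, the members of $S(u)\cup S(u')$ are pairwise adjacent. Since $O$ is right-angled, they have a common point in $O$, unless there are none. So Lemma \ref{lem:signs} applies to $\cA$.

Denote by $[\sigma,\tau]$, for $\sigma\subset\tau\subset\cA$, the sign region lying beyond the walls in $\sigma$, on those in $\tau\setminus\sigma$, and on the side of $o$ of all the others. The carrier of $u$ has $\tau=S(u)$. In particular, the sets $S(u)$ of adjacent facets are nested.

Suppose that $\tau$ is a simplex of $K_0$ with a vertex in $\cA_1$, and let $F_\tau$ be the corresponding face of $O$. All facets of $O$ meeting $F_\tau$ belong to $\cA$. Therefore $[\sigma,\tau]$ consists of the points where $\Bd P$ is hit by the rays normal to $F_\tau$ whose directions lie in the cone spanned by the outward normals of $\sigma$. As $F_\tau\subset\Int P$, we conclude that
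\begin{equation}\label{eq:cells}
\text{$[\sigma,\tau]$ is a ball if $\sigma\neq\emptyset$, and it is empty if $\sigma=\emptyset$.}
\end{equation}

Define $\mu(u)$, a vertex of $K'$, as follows. If $S(u)$ meets $\cA_1$, then $\mu(u)$ is the barycenter of $\lambda(S(u))$. Otherwise $u$ misses the coordinate hyperplanes, because $\cA_1$ bounds a compact subset of $\Int P$ in each of them, and $\mu(u)$ is the orthant containing $u$. In the second case we still have $\mu(u)=\lambda(A)$ for all $A\in S(u)$, since $A^+$ then lies in one orthant. By \eqref{eq:cells}, a facet with $S(u)=\emptyset$ is never adjacent to one with $S(u')\cap\cA_1\neq\emptyset$. It follows that $\mu\colon T\to K'$ is an equivariant simplicial map.

Over the open simplices of $K'$ of positive dimension, $\mu$ is a composition
\[T\longrightarrow J\longrightarrow K_0'\longrightarrow K'.\]
Here $J$ is the complex of chains of intervals $[\sigma,\tau]$ of non-empty simplices of $K_0$, that is, the derived subdivision of the standard cubical subdivision of $K_0$. The first map takes carriers. In each chain that occurs, the largest $\tau$ meets $\cA_1$, so the fibers are contractible by \eqref{eq:cells} and Lemma \ref{lem:carrier}. The second map $[\sigma,\tau]\mapsto\tau$ is the carrier map of the subdivision $J$ of $K_0$, and the third one is derived from $\lambda$. Both have contractible fibers.

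Finally, $K$ subdivides $\Sigma$, so Lemma \ref{lem:carrier} gives a carrier map $K'\to\Sigma'$ with contractible fibers. Let $\rho\colon T\to\Sigma'$ be its composition with $\mu$. The blocks of $\rho$ over simplices of positive dimension are contractible. The boundary of the block of a vertex is thus homotopy equivalent to the link of that vertex, a $3$-sphere. This block is a codimension zero submanifold of $\Bd P\cong S^4$, so it is contractible too, by van Kampen and Mayer--Vietoris.

\smallskip\noindent\textbf{Step 3: passing to a chamber.}
For a simplex $\sigma$ of $\Sigma$, let $D_\sigma$ be the block of the corresponding vertex of $\Sigma'$, and let $W_\sigma$ be the stabilizer of $\sigma$. If $D_\sigma$ meets the mirror of a reflection $r\in W$, then $\sigma$ and $r\sigma$ are nested, hence equal. So $D_\Delta$ lies in the interior of a chamber $C$ of $W$. For $\sigma\subset\Delta$, the connected set $D_\sigma$ meets $D_\Delta$, and hence lies in the interior of $W_\sigma C$. It follows that only the sets $D_I$, with $I$ a face of $\Delta$, meet $C$.

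Put $Q=P\cap C$ and $F_I=D_I\cap C$, and let $M_j$ be the facet of $Q$ through $o$ whose reflection is conjugate to $s_j$. A mirror of $W$ which meets a facet of $P$ in codimension one either is orthogonal to it or bisects a dihedral angle of $P$. This proves (i).

Let $D$ be the block of a chain of faces of $\Delta$ with largest element $I$. It is invariant under $W_I$, and it meets $M_j$ only if $j\notin I$. The stabilizer of a point of $D$ preserves each of the sets $D_\sigma$ through that point. So the mirrors are transverse to the blocks, and the intersections in (ii) are manifolds with the stated dimension and boundary.

The folding map onto $C$ retracts $D$ to $D\cap C$, which is therefore contractible. Now let $N$ be a non-empty set of indices disjoint from $I$. The group generated by the reflections in $M_j$, $j\in N$, is a $2$-group, so its fixed set in $D$ is $\Z_2$-acyclic by Smith theory. Since the generators of $W$ are pairwise non-conjugate, folding retracts this fixed set to $D\cap\bigcap_{j\in N}M_j$. The latter is thus a $\Z_2$-acyclic compact manifold, contained in the $3$-sphere in which a mirror meets $\Bd P$. Hence it is a ball. The intersections involving only the $M_j$ are convex, and (ii) follows.
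\end{proof}

\section{Gluing hyperbolic polytopes}\label{sec:gluing}

\begin{proposition}\label{prop:realize}
Let $\Omega$ be a gluing pattern such that $|\Omega|$ is a closed connected PL manifold. Then $|\Omega|$ is PL homeomorphic to $\Hy^5/\Gamma$ for some finite index subgroup $\Gamma<\Lambda$.
\end{proposition}

\begin{proof}
The reflections in the facets of $Q$ generate a finite index subgroup $\Lambda_Q<\Lambda$, with fundamental domain $Q$ and the usual Coxeter presentation. Let the reflection in $M_j$ act on $\Omega$ as $s_j$, and those in the facets forming $F_I$ as $t_I$. If two facets meet and are not both of the form $M_j$, then the corresponding involutions commute, and the angle is $\pi/2k$. So we obtain an action of $\Lambda_Q$, which is transitive because $|\Omega|$ is connected. If $\Gamma$ is the stabilizer of a point, then $\Hy^5/\Gamma$ is the quotient of $\Omega\times Q$ defined as in Definition \ref{def:pattern}.

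We compare this quotient with $|\Omega|$. Call \textsl{faces} of $Q$ the intersections in Proposition \ref{prop:block}(ii) and $Q$ itself. For each face $F$, with counterpart $F_0$ in $Q_0$, we construct inductively a contractible manifold $\widehat F$ whose boundary is the union of $F$, $F_0$ and the manifolds $\widehat G$ for the proper faces $G$ of $F$.

Faces of dimension at most $3$ are balls by the Poincar\'e conjecture, and for them we take products. If $\dim F=4$, the prescribed boundary is a homotopy $4$-sphere, so it bounds a contractible manifold \cite{KM}. If $F=Q$, it is a homotopy $5$-sphere, hence a standard PL sphere, and we take the cone.

Glue $\Omega\times\widehat Q$ by the same rule as before. Along $\widehat F$ the result $V$ has the same normal structure as $|\Omega|$ has along $F_0$. So $V$ is a PL cobordism between $\Hy^5/\Gamma$ and $|\Omega|$. It is built from either end by attaching copies of the contractible manifolds $\widehat F$ along contractible parts of their boundaries. Each attachment is a simple homotopy equivalence, since both spaces involved are simply connected. As $\dim V=6$, the $s$-cobordism theorem shows that $V$ is a product.
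\end{proof}

\section{Folding cubulated manifolds}\label{sec:grids}

Let $n=4$ or $5$. Consider a cubulation of an $n$-manifold in which each cube is identified with $[-1,1]^n$, and the gluing maps are restrictions of sign changes of the coordinates. Every edge then has a \textsl{color} in $\{1,\dots,n\}$. A \textsl{corner} is a pair $(C,x)$ formed by an $n$-cube and one of its vertices. Let $s_j(C,x)$ be the corner at $x$ on the other side of the facet of $C$ through $x$ normal to the $j$-th direction.

\begin{definition}
The cubulation is a \textsl{grid} if these involutions satisfy the relations of $W$. A \textsl{grid atlas} on a manifold is an atlas with values in manifolds with grids, whose transition maps are locally given by sign changes in the coordinates of the cubes.
\end{definition}

Dividing every cube into $k^n$ equal cubes turns a grid into a grid, because all the exponents of $W$ are even. Given a grid atlas and a compact set, a fine enough subdivision cubulates a neighborhood of that set by embedded cubes.

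\begin{lemma}\label{lem:cubical}
Let $S$ be a closed connected two-sided locally flat hypersurface in a manifold with a grid atlas. Then $S$ is isotopic, inside any given neighborhood, to a union of faces of some subdivision.
\end{lemma}

\begin{proof}
Let $V$ be a finite union of cubes in the given neighborhood, with $S\subset\Int V$. Suppose that $L$ is a cell decomposition of $V$ whose cells are unions of faces of a subdivision. (We allow the cells along the frontier of $V$ to be arbitrary cones.) The dual cells of $L'$ form the handle decomposition of $L$. This is obtained by removing a regular neighborhood of the $0$-skeleton, then one of what remains of the $1$-skeleton, and so on, each neighborhood being compatible with all the previous subpolyhedra.

For a cubical subcomplex, the cubes of the threefold subdivision meeting it form such a neighborhood. By uniqueness of regular neighborhoods \cite[Chapter 3]{RS}, an isotopy preserving the cells of $L$ makes the dual cells of $L'$ cubical.

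Start with the cubulation $L$ of $V$, and repeat the argument with the dual complex just obtained. By induction, the dual cells of any iterated derived subdivision of $L$ can be made cubical. One of these subdivisions contains $S$ as a full subcomplex \cite[Chapter 1]{Ze}. A regular neighborhood of $S$ is then a union of dual cells, and either of its boundary components is isotopic to $S$.
\end{proof}

\begin{definition}
A \textsl{folded grid} consists of a $5$-manifold $Y$ with a grid atlas, a compact codimension zero submanifold $M\subset Y$, and an involution $\theta$ of a neighborhood of $\Bd M$. We require that $\theta$ preserve the atlas and $M$, and send each component of $\Bd M$ to a different one. We write $M/\theta$ for the closed manifold obtained by gluing $\Bd M$ to itself via $\theta$.
\end{definition}

\begin{proposition}\label{prop:pattern}
For every folded grid there is a gluing pattern $\Omega$ with $|\Omega|\cong M/\theta$.
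\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:cubical} to one component of $\Bd M$ in each pair, and transport the isotopy by $\theta$. After subdividing, we may assume that $M$ is a union of cubes, that a neighborhood of $M$ is cubulated, and that $\theta$ is defined on all cubes meeting $\Bd M$.

Let $\Omega$ be the set of corners $(C,x)$ with $x\in M$. The cube $C$ is not required to lie in $M$. The $s_j$ act on $\Omega$. Let $C_I$ be the face of $C$ through $x$ spanned by the directions in $I$, and put
\[
t_I(C,x)=\begin{cases}(C,x')&\text{if }C_I\subset M,\\ (\theta C,\theta x)&\text{otherwise,}\end{cases}
\]
where $xx'$ is the edge of $C$ of color $\min I$. In the second case $x\in\Bd M$, so the formula makes sense.

These maps are involutions. If $j\notin I$, then $s_j$ does not change the face $C_I$, so it commutes with $t_I$. Let $I\subset J$. If $C_J\subset M$, then $t_I$ and $t_J$ move $x$ along edges of $C_J$, and they commute. If $C_J\not\subset M$, then $t_J$ acts as $\theta$ on both $(C,x)$ and $t_I(C,x)$, and again they commute. Thus $\Omega$ is a gluing pattern.

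To identify $|\Omega|$, perform first the gluings by the $s_j$. For each vertex $x$ of $M$ we get a ball $\St(x)$, the cone over the link $L_x$ of $x$ in $Y$. The sets $h_I$ assemble into the dual cells of $L_x'$. Let $Z\subset L_x$ be the link of $x$ in $M$. Put $\widehat Z=Z$ if $x\notin\Bd M$. Otherwise $Z$ is a $4$-ball, and we put $\widehat Z=Z\cup a*\Bd Z$ for a new vertex $a$. Define a simplicial map
\[\psi\colon L_x'\to\widehat Z\]
by sending a simplex of $Z$ to its vertex of least color, and any other simplex to $a$.

We claim that the blocks of $\psi$ are balls. Let $\kappa$ be a simplex of $Z$ with vertices $v_0,\dots,v_k$ in increasing order of color. A chain mapped onto $\kappa$ splits into consecutive segments, with least vertices $v_k,\dots,v_0$. Forget these segments one at a time, starting from the lowest. Each of the resulting projections has cones as point inverses, since the simplices available for the segment of $v_i$ have the least element $v_i\cdots v_k$. So the fiber over $\kappa$ is contractible.

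For $\kappa\subset\Bd Z$, forgetting the simplices outside $Z$ projects the fiber over $a*\kappa$ to the analogous fiber over $\kappa$ for the complex $\Bd Z$. The point inverses are homotopy equivalent to the open balls $\lk(\tau,L_x)\setminus\lk(\tau,Z)$, with $\tau\subset\Bd Z$. So this fiber is contractible too, and all blocks of dimension at most $3$ are balls. The block of a vertex of $Z$ is a regular neighborhood of a cone. The block of $a$ is the closed complement of a regular neighborhood of the ball $Z$. Hence these are balls as well, which proves the claim.

For a cube $c$ of $M$ of any dimension and a vertex $x$ of $c$, let $c_x$ be the corresponding simplex of $Z$. Put $E(c,x)=D(c_x,\psi)$, or $E(c,x)=\St(x)$ if $c=x$. For $c\subset\Bd M$, put also $E^\Bd(c,x)=D(a*c_x,\psi)$. These balls are arranged in $\St(x)$ exactly as the dual cells of $c$ in $M$ and in $\Bd M$ are arranged in the dual cell of $x$.

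The remaining gluings take place along the blocks of the vertices of $\widehat Z$. Along the block of an edge $xx'$ they send $((C,x),p)$ to $((C,x'),p)$, with $p\in h_I$ and $C_I\subset M$. For $J$ comparable with $I$, this does not affect whether $C_J$ lies in $M$. So if $xx'\subset c$, they carry $E(c,x)$ onto $E(c,x')$ and $E^\Bd(c,x)$ onto $E^\Bd(c,x')$. As they change neither $C$ nor $p$, the copies belonging to the vertices of $c$ become a single ball, with no further identification. Along the block of $a$, the gluings identify $E^\Bd(c,x)$ with $E^\Bd(\theta c,\theta x)$.

Therefore $|\Omega|$ is a regular cell complex with the same face poset as the dual decomposition of $M/\theta$. The two are PL homeomorphic, by coning cell by cell.
\end{proof}

\section{Constructing folded grids}\label{sec:folds}

Let $\cG$ be a pseudogroup of local diffeomorphisms of a smooth $n$-manifold. A \textsl{Haefliger $\cG$-structure} on a space is given by local maps to this manifold, related on overlaps by a cocycle of germs from $\cG$. Such structures can be pulled back by continuous maps. Each has a \textsl{normal bundle} of rank $n$, defined by the differentials of the cocycle. We need two classical theorems.

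\begin{itemize}[leftmargin=*]
\item Up to homotopy, a Haefliger $\cG$-structure on a manifold $X$ is induced by a smooth map $X\to E$, where $E$ is a manifold with a codimension $n$ foliation $\mathcal F$ transversely modeled on $\cG$ (Haefliger \cite{Ha}).
\item If $V$ is a manifold without closed components, the differential is a weak homotopy equivalence from the space of maps $V\to E$ transverse to $\mathcal F$ to the space of bundle epimorphisms from $TV$ to the normal bundle of $\mathcal F$ (Gromov--Phillips \cite{GrP,Ph}).
\end{itemize}

In this section $\cG$ acts on a $5$-manifold with a grid and a smooth structure compatible with its PL structure. It consists of the local diffeomorphisms which preserve the grid atlas.

\begin{proposition}\label{prop:fold}
Let $X$ be a closed connected smooth $5$-manifold with a Haefliger $\cG$-structure whose normal bundle is isomorphic to $TX$. Then $X\cong M/\theta$ for some folded grid.
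\end{proposition}

\begin{proof}
Take $E$ and $\mathcal F$ as above. The hypothesis gives a bundle epimorphism $\Phi$ from $TX$ to the normal bundle of $\mathcal F$. Let $B_0\subset B$ be concentric closed balls in $X$. By the Gromov--Phillips theorem, $\Phi$ is homotopic over $X\setminus B_0$ to the differential of a transverse map $g_0$. Over $B$ it is homotopic to the differential of a small transverse embedding $g_1$. By the same theorem, the restrictions of $g_0$ and $g_1$ to the shell $A=\Int B\setminus B_0$ are joined by a smooth path $g_t$ of transverse maps.

Each transverse map induces a grid atlas. Write $A_t$ for $A$ with the atlas induced by $g_t$. Identify $A$ with $S^4\times(-3,3)$, where the last coordinate increases towards $B_0$.

The path pulls $\mathcal F$ back to a one-dimensional foliation of $A\times[0,1]$ transverse to the slices. Following its leaves, we find $0=t_0<\dots<t_k=1$ and atlas-preserving embeddings
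\[e_i\colon A_{t_i}\supset S^4\times(-2,2)\longrightarrow A_{t_{i+1}}\]
which are $C^1$-close to the inclusion. Let $M$ be the disjoint union of the following pieces, each taken in its own copy of the ambient manifold:
\begin{itemize}[leftmargin=*]
\item $M_0^+$, the part of $X\setminus B_0$ outside $S^4\times\{1\}$;
\item $M_i^-=S^4\times[-1,1]\subset A_{t_i}$, for $0\leq i<k$;
\item $M_i^+\subset A_{t_i}$, the region between $e_{i-1}(S^4\times\{-1\})$ and $S^4\times\{1\}$, for $0<i<k$;
\item $M_k^+\subset B$, the ball bounded by $e_{k-1}(S^4\times\{-1\})$.
\end{itemize}
Near $S^4\times\{1\}$, let $\theta$ match $M_i^+$ and $M_i^-$ by the identity. Near $S^4\times\{-1\}$, let it match $M_i^-$ and $M_{i+1}^+$ by $e_i$. In both cases the two pieces lie on the same side of the sphere, so $\theta$ preserves $M$.

The PL structures defined by the atlases are compatible with the smooth ones. By the uniqueness of smooth triangulations, we may thus replace the spheres by locally flat PL spheres, consistently with $\theta$. The pieces are then PL homeomorphic to $X$ minus an open ball, to copies of $S^4\times[0,1]$, and to a ball. They are glued in a row, so $M/\theta\cong X$.
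\end{proof}

\section{Realizing the tangent bundle}\label{sec:tangent}

We begin by describing the grids to be used. The group $B_2$ of signed permutations acts on $T^2=\R^2/\Z^2$, with quotient a right isosceles triangle. Regard this triangle as a square, by taking the midpoint of the hypotenuse as a fourth vertex. Its preimage tiles $T^2$ by eight squares, with $2$, $4$ or $8$ of them around each vertex. Using the colors $1,2$ in the first factor and $3,4$ in the second, we get a grid on $T^2\times T^2$. It descends to the quotient by any orientation-preserving subgroup of $B_2\times B_2$, provided that this quotient is a manifold.

Let $C$ be the quotient by the diagonal subgroup, and let $\iota$ be the involution of $C$ induced by $(1,-1)$. For a point $((x_1,y_1),(x_2,y_2))$, put $z=x_1+ix_2$ and $w=y_1+iy_2$. The diagonal subgroup acts on $(z,w)$ by signed permutations, and $(1,-1)$ acts by conjugation. As $(\mathbb C/\Z[i])/\pm1=\CP^1$, the space $C$ is homeomorphic to the symmetric square of $\CP^1$, which is $\CP^2$. Under this homeomorphism $\iota$ is complex conjugation. Its fixed set is $\RP^2$, and $S=C/\iota$ is homeomorphic to $S^4$ by the Kuiper--Massey theorem \cite{Ku,Ma}. Being triangulated topological $4$-manifolds, $C$ and $S$ are PL manifolds. Both carry grids, and the quotient map $q\colon C\to S$ preserves the grid atlases away from $\RP^2$.

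Finite group actions on PL $4$-manifolds can be smoothed \cite{La}, so we give $C$ a compatible smooth structure for which $\iota$ is smooth. Let $N$ be a closed invariant tubular neighborhood of $\RP^2$. The smooth structure descends to $S$ outside a smaller neighborhood, and extends to all of $S$, as there are no smoothing obstructions in dimension $4$. Let $\cG_4$ be the pseudogroup of local diffeomorphisms of $C\sqcup S$ preserving the grid atlas.

\begin{lemma}\label{lem:K}
There are a simply connected finite complex $\cK$, classes $U\in H^2(\cK;\Z_2)$ and $y\in H^3(\cK;\Z_2)$, and a Haefliger $\cG_4$-structure on $\cK$ with normal bundle $\xi$, such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item the map $(U,y)\colon\cK\to K(\Z_2,2)\times K(\Z_2,3)$ is $4$-connected;
\item $H_5(\cK;\Z)\cong\Z$, and the four classes $U\Sq^1U$, $\Sq^2\Sq^1U$, $Uy$, $\Sq^2y$ are all non-zero on its generator;
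\item $w_2(\xi)=U$, $w_4(\xi)=U^2+\Sq^1y$ and $p_1(\xi)\equiv0\pmod 3$;
\item $p_1(\xi)$ takes the value $12$ on some $\gamma\in\pi_4(\cK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mapping torus $N_\iota$ of $\iota|_N$ is the disk bundle of a plane bundle $\nu$ over $\RP^2\times S^1$. Let $\cK=N_\iota\cup\operatorname{cone}(\Bd N_\iota)$ be its Thom space, and let $\cT\subset\cK$ be the Thom space over $\RP^2$.

The local projections $N_\iota\to N\subset C$ define a $\cG_4$-structure. Near $\Bd N_\iota$ it is equivalent, through $q$, to a single map to $S$. On $\Bd N_\iota$ this map factors through the $3$-manifold $\Bd N/\iota$, so it is null-homotopic. A null-homotopy extends the structure over the cone.

Let $a$ and $l$ generate the first $\Z_2$-cohomology of $\RP^2$ and $S^1$. The normal bundle of $\RP^2$ in $\CP^2$ has total Stiefel--Whitney class $1+a+a^2$, and $\iota$ acts on it as $-1$. Hence
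\[w_1(\nu)=a,\qquad w_2(\nu)=a^2+al.\]
Let $U$ be the Thom class and $y=lU$. Then $\Sq^1U=aU$ and $U^2=(a^2+al)U$. Since $a^3=l^2=0$, each of the four classes in (ii) equals $a^2lU$. The Thom isomorphism with twisted coefficients gives
\[H_2(\cK)\cong\Z_2,\qquad H_3(\cK)\cong\Z_2,\qquad H_4(\cK)\cong\Z,\qquad H_5(\cK)\cong\Z.\]
Here $y$ detects $H_3$, and $H_4$ is generated by the top cell of $\cT$. This proves (ii).

The space $\cK$ is simply connected, and Whitehead's exact sequence \cite{Wh} reads
\[\pi_4(\cK)\to H_4(\cK)\to\Z_4\to\pi_3(\cK)\to H_3(\cK)\to0 .\]
The second map is given by the Pontryagin square of $U$. It is onto, because $U^2\neq0$ on $\cT$. So $\pi_3(\cK)\cong H_3(\cK)$, which proves (i). Moreover, four times a generator of $H_4(\cK)$ is spherical.

Pull the structure back by the degree one collapse $C\to\cT$. On $N$ we get the tautological structure of $C$. On the complement, both structures are given by maps to $S$, which agree on the boundary. So the two normal bundles differ by a multiple of $TS$, and the pullback of $\xi$ is stably isomorphic to $TC$. Thus, on the top cell of $\cT$, the class $p_1(\xi)$ takes the value $\pm3$ and $w_4(\xi)$ is non-zero. This gives (iv). It also gives the last claim in (iii), as $H^4(\cK;\Z_3)$ is detected on $\cT$.

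Stiefel--Whitney classes depend only on the underlying topological bundle. To compute them, we may therefore let $q$ be fiberwise squaring on $N$. Since $TS$ is stably trivial, $\xi$ is then stably the difference element of $\nu$ and its square, identified off the zero section by the derivative of squaring. This element is pulled back from the universal Thom space $MO(2)$. Hence
\[w_2(\xi)=\varepsilon_0U,\qquad w_4(\xi)=\varepsilon_1U^2+\varepsilon_2w_1(\nu)^2U\]
for universal constants $\varepsilon_i\in\Z_2$. For a complex line bundle with Euler class $x$, the total class is $(1+x)/(1+2x)=1+x$. So $\varepsilon_0=1$ and $\varepsilon_1=0$, and evaluation on $\cT$ gives $\varepsilon_2=1$. Thus $w_4(\xi)=a^2U=U^2+\Sq^1y$.
\end{proof}

Give $\R$ its standard grid, of color $5$, and give $S^5$ the grid obtained by doubling a cube, with a compatible smooth structure. From now on, $\cG$ is the pseudogroup of Section \ref{sec:folds} for the manifold $((C\sqcup S)\times\R)\sqcup S^5$.

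\begin{proposition}\label{prop:tangent}
Every closed connected smooth $5$-manifold $X$ has a Haefliger $\cG$-structure whose normal bundle is isomorphic to $TX$.
\end{proposition}

\begin{proof}
Write $w_i=w_i(X)$. The Wu classes $v_3$ and $v_4$ vanish, that is,
\begin{equation}\label{eq:wu}
w_1w_2=0,\qquad w_4+w_1w_3+w_2^2+w_1^4=0 .
\end{equation}
On classes with values in the top degree, $\Sq^1$ and $\Sq^2$ are multiplication by $w_1$ and $w_2+w_1^2$. We also have $p_1(X)\equiv0\pmod3$. Indeed, on an orientation cover, multiplication by $p_1$ from $H^1(\,\cdot\,;\Z_3)$ to $H^5(\,\cdot\,;\Z_3)$ is the first Steenrod power up to sign, and this vanishes in degree one.

Let $L$ be the orientation line bundle, and let $\eta$ be the orientable stable bundle $TX-L$. By \eqref{eq:wu},
\[w_2(\eta)=w_2,\qquad w_4(\eta)=w_4+w_1w_3+w_1^2w_2=w_2^2+w_1^4 .\]

\smallskip\noindent\textbf{Step 1: a map to $\cK$.}
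Put $y_X=\Sq^1w_2+w_1^3$, so that $\Sq^1y_X=w_1^4$. Note that
\[w_1^2\Sq^1w_2=\Sq^1(w_1^2w_2)=0,\qquad w_1^5=\Sq^1(w_1^4)=0 .\]
Together with \eqref{eq:wu}, this gives
\begin{equation}\label{eq:four}
w_2\Sq^1w_2=\Sq^2\Sq^1w_2=w_2y_X=\Sq^2y_X .
\end{equation}
Let $B=K(\Z_2,2)\times K(\Z_2,3)$, and consider the map $(w_2,y_X)\colon X\to B$. By Lemma \ref{lem:K}(i) and the Hurewicz theorem, there is just one obstruction to lifting it to $\cK$. This is the image of the fundamental class of $X$ in $H_5(B,\cK)$, with coefficients $\Z$ if $X$ is orientable and $\Z_2$ otherwise.

The four classes of Lemma \ref{lem:K}(ii) come from a basis of $H^5(B;\Z_2)$. By \eqref{eq:four}, the image of the fundamental class in $H_5(B;\Z_2)$ is either zero or the image of the generator of $H_5(\cK;\Z)$. The same then holds integrally in the orientable case, because $H_5(B;\Z)\cong\Z_2^3$ injects into $H_5(B;\Z_2)$. So the obstruction vanishes, and there is $g\colon X\to\cK$ with $g^*U=w_2$ and $g^*y=y_X$.

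\smallskip\noindent\textbf{Step 2: the stable class.}
By Lemma \ref{lem:K}(iii), the bundles $g^*\xi$ and $\eta$ have the same $w_2$ and $w_4$, and the same $p_1$ modulo $3$. In particular, they are stably isomorphic over the $3$-skeleton. Let $\delta\in H^4(X;\pi_4BSO)=H^4(X;\Z)$ be a difference class on the $4$-cells. A generator of $\pi_4BSO$ has $w_4\neq0$ and $p_1=\pm2$. Hence $\delta$ vanishes modulo $2$ and modulo $3$, and so $\delta=6\delta'$ for some $\delta'$.

By Lemma \ref{lem:K}(iv), $\gamma$ maps to six times a generator of $\pi_4BSO$. Alter $g$ on the $4$-cells by $\gamma$ times a cocycle representing $\pm\delta'$. The new map still extends over the $5$-cells, and for the right sign $g^*\xi$ becomes stably isomorphic to $\eta$ over the $4$-skeleton.

\smallskip\noindent\textbf{Step 3: the top cell.}
The constant map to $0\in\R$, with the cocycle of $L$ acting by $x\mapsto\pm x$, is a Haefliger structure with normal bundle $L$. Its product with the pullback of the structure of $\cK$ is a $\cG$-structure with normal bundle $g^*\xi\oplus L$.

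Bundles of rank $5$ over a $4$-complex are in the stable range. So this bundle is isomorphic to $TX$ outside a ball, and the two differ by an element of $\pi_4SO(5)\cong\Z_2$. This group is generated by the clutching map of $TS^5$.

If the element is non-zero, we correct it as follows. Homotope the structure so that, on a small ball, it is the constant map to a generic point of a cube. Near such a point the smooth structure is the linear one, so an element of $\cG$ identifies it with a point of $S^5$. Then insert on the ball a map of degree one to $S^5$.
\end{proof}

\section{Proofs of Theorems \ref{ThmA} and \ref{ThmB}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Give $X$ a smooth structure compatible with its PL structure. By Propositions \ref{prop:tangent} and \ref{prop:fold}, $X$ is PL homeomorphic to $M/\theta$ for some folded grid. Proposition \ref{prop:pattern} identifies $M/\theta$ with the realization of a gluing pattern. By Proposition \ref{prop:realize}, this is PL homeomorphic to $\Hy^5/\Gamma$ with $\Gamma$ of finite index in $\Lambda$.
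\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Write $X\cong\Hy^5/\Gamma$ as in Theorem \ref{ThmA}. By Selberg's lemma, $\Gamma$ has a torsion-free orientation-preserving normal subgroup $\Gamma_0$ of finite index. Then $X$ is the quotient of the closed hyperbolic manifold $\Hy^5/\Gamma_0$ by $\Gamma/\Gamma_0$.

As $X$ has no boundary, $\Gamma$ contains no reflections, and the singular set has codimension at least two. If $X$ is orientable, it follows that $\Gamma$ lies in the orientation-preserving subgroup $\Lambda^+$. The quotient $\Hy^5/\Lambda^+$ is the double of $\Xi$, and the projection $\Hy^5/\Gamma\to\Hy^5/\Lambda^+$ is the required branched covering. Over a $3$-face with angle $\pi/m$, the branching indices are indices of subgroups of a cyclic group of order $m$.
\end{proof}

\section{Final examples and remarks}

\begin{example}
Theorem \ref{ThmA} applies to $T^5$, to the lens spaces, to the Wu manifold $SU(3)/SO(3)$, and to non-orientable manifolds such as $\RP^2\times S^3$ and $\RP^4\times S^1$. The last product has $w_1^4\neq0$, which is why the term $w_1^3$ appears in $y_X$. The Wu manifold has $w_2w_3\neq0$, so by \eqref{eq:four} it requires $y_X\neq0$ as well. For these two manifolds, the subcomplex $\cT$ could not replace $\cK$ in the proof.
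\end{example}

\begin{example}
Every finitely presented group is the fundamental group of a closed $5$-manifold. Hence it is the fundamental group of $\Hy^5/\Gamma$ for some finite index subgroup $\Gamma<\Lambda$. So the action of $\Lambda$ on $\Hy^5$ is telescopic in the sense of \cite{PP}, and the quotients can be taken to be manifolds.
\end{example}

\begin{remark}
We do not treat manifolds with boundary, where the $s$-cobordism argument would have to be applied in one dimension less. Nor do we prove anything for $n\geq6$. The construction of $Q$ depends on the compactness of the facets that rooms share, and these are right-angled polytopes of dimension $n-1$.
\end{remark}

\end{document}
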